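\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\algnewcommand\Input{\item[\textbf{Input:}]}
\algnewcommand\Output{\item[\textbf{Output:}]}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\wn}[2]{\|#1\|_{[#2]}}

\title{Kernel machines in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a kernel support vector machine on $N$ arbitrary points in a fixed dimension can be trained to accuracy $\varepsilon$ in $N\,\mathrm{polylog}(N/\varepsilon)$ operations. The bound holds for Gaussian, Laplace, Mat\'ern and rational quadratic kernels at every bandwidth, depends polylogarithmically on the regularization parameter, and extends to all convex Lipschitz losses. No low-rank assumption is needed. We carry the inverse Kalman filter from time to spatial scale, so that a Gaussian process fit can be revised in polylogarithmic time when one observation or its noise variance changes. We couple this filter with an interior point method that needs only a nearly linear number of such changes.
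\end{abstract}

\section{Introduction}
\label{sec:intro}

Kernel machines are a standard tool for classification and nonparametric regression. Given inputs $x_1,\dots,x_N\in\R^d$ and a kernel $c$ with reproducing kernel Hilbert space $\mathcal H$, they minimize
\begin{equation}
P(f)=\frac12\|f\|_{\mathcal H}^2+\sum_{i=1}^N \ell_i(f(x_i)),\qquad f\in\mathcal H,
\label{equ:P}
\end{equation}
where each loss $\ell_i:\R\to\R$ is convex and $A$-Lipschitz. The regularization parameter is absorbed in $A$. The hinge loss $\ell_i(u)=A\max(0,1-\chi_iu)$ with labels $\chi_i=\pm1$ gives the support vector machine (SVM) \cite{cortes}. Other losses give kernel logistic, quantile and support vector regression. The minimizer is $f^*=\sum_i\alpha_i^*c(\cdot,x_i)$ with $-\alpha^*_i\in\partial\ell_i(f^*(x_i))$. Thus $|\alpha_i^*|\le A$, and the problem is governed by the dense matrix $K=[c(x_i,x_j)]$.

We consider mixtures of Gaussian kernels,
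\begin{equation}
c(x,x')=\sum_{j=1}^m \pi_j\exp\Big(-\frac{\|x-x'\|^2}{2\gamma_j^2}\Big),\qquad \pi_j>0,\quad \sum_{j=1}^m\pi_j\le1,
\label{equ:c}
\end{equation}
and write $J=1+\lfloor\log_4(\gamma_{\max}/\gamma_{\min})\rfloor$ for the number of scales spanned by the bandwidths. The Gaussian kernel has $m=J=1$. The Laplace, Mat\'ern and rational quadratic kernels reduce to (\ref{equ:c}) with polylogarithmic $m$ and $J$, as shown in Section \ref{sec:standard}.

In a fixed dimension, $K$ can be applied to a vector in nearly linear time \cite{greengard}, and kernel sums can be maintained dynamically \cite{huang}. Training is harder. The guarantees for gradient methods involve a number of iterations that is polynomial in the inverse accuracy or in a condition number. Classical interior point methods avoid this dependence, but their bounds allow about $N^{1/2}$ linear solves \cite{nesterov}, so even an optimal linear solver would give a cost of about $N^{3/2}$.

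Faster high-accuracy methods are known when $K$ has low rank \cite{fine}. The strongest result of this kind, and the closest to ours, is due to Gu, Song and Zhang \cite{gsz}. They train Gaussian kernel SVMs in $N^{1+o(1)}\log(1/\varepsilon)$ time for $d=\cO(\log N)$, provided that the squared radius of the data, in units of the bandwidth, is sublogarithmic. Without the radius condition, the strong exponential time hypothesis excludes strongly subquadratic high-accuracy algorithms once $d$ grows faster than $\log N$ \cite{backurs,gsz}. These results leave open the case of low dimension and arbitrary bandwidth, even in the plane. This case matters statistically, as fast learning rates use bandwidths that shrink like a power of $N$ \cite{steinwart}, and the numerical rank of $K$ is then a power of $N$. For Laplace and Mat\'ern kernels, the rank needed for high accuracy is large even at a fixed bandwidth.

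We settle this case by building on the \emph{inverse Kalman filter} (IKF) of Fang and Gu \cite{fanggu}. They observed that, once the gains of a Kalman filter are known, its recursions can be driven in reverse. The dense covariance of a dynamic linear model is thereby applied through a small state and is never formed. Their setting has scalar inputs and Gaussian observations. We let spatial scale play the role of time, and use the reversed recursion to represent the iterate of an interior point method without ever writing it down.

Throughout, we count operations on real numbers. Arithmetic, comparison, the floor, square root, exponential and logarithm, a uniform random draw, and an evaluation of a loss each have unit cost. The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm.

\begin{theorem}[Training with nearly linear cost]
\label{thm:main}
Let $c$ have the form (\ref{equ:c}), let $0<\varepsilon\le A^2$, and put $\Xi=20NA^2/\varepsilon$. For any inputs and any convex $A$-Lipschitz losses, a randomized algorithm uses
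\[
(m+N)\,\{d(J+\log\Xi)\}^{\cO(d)}
\]
operations and, with probability at least $1-\Xi^{-100}$, returns $\hat\alpha\in\R^N$ such that $\|\hat\alpha\|_1\le 3NA$ and $\hat f=\sum_i\hat\alpha_ic(\cdot,x_i)$ satisfies $P(\hat f)\le P(f^*)+\varepsilon$. On the same event it returns a number within $\varepsilon$ of $P(f^*)$. The constant in the exponent is absolute.
\end{theorem}

By strong convexity, $|\hat f(x)-f^*(x)|\le(2\varepsilon)^{1/2}$ for every $x\in\R^d$. The inputs may be clustered, repeated or widely spread. Section \ref{sec:IKF} constructs the filter, Section \ref{sec:convex} couples it with an interior point method, and Section \ref{sec:standard} treats standard kernels and SVMs with an intercept. All proofs are in the appendices.

\section{Inverse Kalman filter across scales}
\label{sec:IKF}

This section shows how to maintain $\Sigma^{-1}y$, where $\Sigma=K+\Lambda$ and $\Lambda=\diag(V_1,\dots,V_N)$, while single entries of $y$ and $\Lambda$ change. The interior point method produces very uneven variances, so we assume only that $\lambda\le V_i\le1/\lambda$ for some $\lambda\in(0,1]$. Nearly linear factorizations are known for Green's functions of elliptic operators at homogeneously distributed inputs \cite{sso,sko}, and hierarchical approximations of the inverse are known to exist for related kernels on graded designs \cite{afm}. Those guarantees do not cover arbitrary, changing variances.

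Fix an accuracy $\eta\in(0,1]$ and define
\[
L=\max\Big\{J,\log\frac{8N}{\lambda\eta}\Big\},\quad H=e^{520dL},\quad r=\lceil22\log H\rceil,\quad h_k=4^{k+1}L^{1/2}\gamma_{\min}.
\]
For $k=1,\dots,J$, let $c_k$ collect the terms of (\ref{equ:c}) with $4^{k-1}\le\gamma_j/\gamma_{\min}<4^k$. These terms satisfy
\begin{equation}
4L^{1/2}<h_k/\gamma_j\le16L^{1/2}.
\label{equ:scale}
\end{equation}
Let $K_k$ be the kernel matrix of $c_k$ and $\Sigma_k=\Lambda+K_1+\dots+K_k$, so that $\Sigma_0=\Lambda$ and $\Sigma_J=\Sigma$.

We measure off-diagonal decay by conjugating with exponential weights, following Combes and Thomas \cite{combes}. For an $N\times N$ matrix $S$ and $a\ge0$, let
\[
\wn{S}{a}=\max_{\|\omega\|_1\le a}\|D_\omega SD_\omega^{-1}\|,\qquad D_\omega=\diag(e^{\omega^Tx_1},\dots,e^{\omega^Tx_N}).
\]
This norm is submultiplicative and nondecreasing in $a$, and
\begin{equation}
\max_{i,j}|S_{ij}|e^{a\|x_i-x_j\|_\infty}\le\wn{S}{a}\le N\max_{i,j}|S_{ij}|e^{a\|x_i-x_j\|_\infty}.
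\label{equ:entries}
\end{equation}

\begin{lemma}[Decay of the precision for arbitrary inputs and variances]
\label{lemma:decay}
Let $0\le k\le J$ and $0\le a\le2/h_k$. If $\wn{S-\Sigma_k}{a}\le\lambda/4$, then $S$ is invertible, $\wn{S^{-1}}{a}\le2/\lambda$, and $\wn{S}{a}\le\lambda^{-1}+2N+1$.
\end{lemma}

General bounds for inverses of banded matrices give a decay length proportional to the square root of the condition number \cite{demko}. In Lemma \ref{lemma:decay}, the decay length exceeds the bandwidth only by a factor of order $L^{1/2}$.

We next put the covariance in state space form. A \emph{level-$k$ cube} is a set $h_k(n+[0,1)^d)$, $n\in\mathbb Z^d$, that contains an input. For two such cubes, let $\dist(Q,Q')=\|n-n'\|_\infty$. The \emph{parent} of a cube is the cube of the next level that contains it. Cubes at distance $l$ have parents at distance at most $\lceil l/4\rceil$. A block matrix indexed by cubes is \emph{$l$-banded} if its $(Q,Q')$ block vanishes whenever $\dist(Q,Q')>l$.

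On a cube with center $o$, use the coordinates $u=(x-o)/h_k$ and the $r^d$ monomials whose degree in each coordinate is less than $r$. Let $B_k$ have one row per input and one block column per cube. Row $i$ holds the monomials of the cube containing $x_i$, evaluated at $x_i$, and is zero elsewhere. Expanding the monomials of a parent on its children gives $B_{k+1}=B_kG_k$, where the only nonzero block in block row $Q$ of $G_k$ is at the parent of $Q$. Finally, let $W_k$ be the symmetric $1$-banded matrix whose $(Q,Q')$ block holds the Taylor coefficients of $c_k(x,x')$ for these monomials, expanded at the two centers.

\begin{lemma}[State space form of the covariance]
\label{lemma:basis}
For $k=1,\dots,J$, we have $\|W_k\|_F\le H$ and $\wn{B_kW_kB_k^T-K_k}{2/h_k}\le e^{-5L}$.
\end{lemma}

Up to this error, $\Sigma$ has the algebraic form of the covariance of a dynamic linear model with transitions $G_k$, state noise covariances $W_k$, observation matrix $B_1$ and observation noise $\Lambda$. We never need $W_k$ to be positive semidefinite. Filtering over scale goes back to \cite{chou}. Splitting a kernel into Gaussian scales with local expansions is standard in fast summation \cite{jiang}, and elimination from fine to coarse scales appears in \cite{gines}.

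The filter starts from $M_1=B_1^T\Lambda^{-1}B_1$ and $g_1=B_1^T\Lambda^{-1}y$, and for $k<J$ it computes
\begin{equation}
M_{k+1}=G_k^T(M_k-M_kZ_kM_k)G_k,\qquad g_{k+1}=G_k^T(g_k-M_kZ_kg_k).
\label{equ:filter}
\end{equation}
The exact gain $(I+W_kM_k)^{-1}W_k$ is dense. As in sparse approximate inverse preconditioning \cite{grote}, we replace it at each level $k\le J$ by a banded least squares solution,
\begin{equation}
Z_k=\tfrac12(\tilde Z_k+\tilde Z_k^T),\qquad
\tilde Z_k=\mathop{\rm argmin}_{Z\ r\text{-banded}}\|(I+W_kM_k)Z-W_k\|_F .
\label{equ:gain}
\end{equation}
This minimization splits into one small problem per block column. The reverse recursion is
\begin{equation}
\theta_J=Z_Jg_J,\qquad \theta_k=G_k\theta_{k+1}+Z_k(g_k-M_kG_k\theta_{k+1}),\quad k=J-1,\dots,1.
\label{equ:reverse}
\end{equation}
As in the IKF, and in the classical smoother, each step propagates a state and corrects it with a stored gain.

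\begin{algorithm}[t]
\caption{The IKF across scales}
\label{alg:IKF}
\begin{algorithmic}[1]
\Input{The matrices $B_k,G_k,W_k$ and $\Lambda$, and a vector $y$.}
\State Compute $M_k$, $Z_k$ and $g_k$ for $k=1,\dots,J$ by (\ref{equ:filter})--(\ref{equ:gain}).
\State Compute $\theta_J,\dots,\theta_1$ by (\ref{equ:reverse}).
\Output{$\Lambda^{-1}(y-B_1\theta_1)$.}
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Accuracy of the filter]
\label{lemma:accuracy}
The minimizers in (\ref{equ:gain}) are unique. The output of Algorithm \ref{alg:IKF} is $Xy$, where the matrix $X=X(\Lambda)$ does not depend on $y$ and $\|X-\Sigma^{-1}\|\le\eta$.
\end{lemma}

The part of $\theta_k$ within distance $r$ of a cube depends only on the part of $\theta_{k+1}$ within distance $r$ of its parent. Hence (\ref{equ:reverse}) is a state space recursion along the tree of cubes, with a state of polylogarithmic dimension. Changing one observation alters only a few of its transitions, although it may alter every entry of $Xy$. This gives the following result, which is all that Section \ref{sec:convex} needs besides Lemma \ref{lemma:accuracy}.

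\begin{lemma}[Update, query and sample with polylogarithmic cost]
\label{lemma:dynamic}
Let $w_1,\dots,w_N$ be positive weights. After $(m+N)(dL)^{\cO(d)}$ operations of preprocessing, each of the following takes $(dL)^{\cO(d)}$ operations in the worst case:
\begin{enumerate}
\item[(i)] change $(V_i,y_i,w_i)$ for one index $i$, keeping $V_i\in[\lambda,1/\lambda]$ and $w_i>0$;
\item[(ii)] return $(Xy)_i$ for a given $i$;
\item[(iii)] return $\sum_jw_j(Xy)_j^2$ and, if it is positive, draw $i$ with probability proportional to $w_i(Xy)_i^2$.
\end{enumerate}
\end{lemma}

\section{Nonparametric estimation with convex losses}
\label{sec:convex}

We now reduce (\ref{equ:P}) to the operations of Lemma \ref{lemma:dynamic}. Replacing $\ell_i(u)$ by $\ell_i(Au)/A^2$, $f$ by $f/A$ and $\varepsilon$ by $\varepsilon/A^2$ leaves $\Xi$ unchanged. We therefore assume $A=1$ in this section and in Appendix B. Every value $f^*(x_i)$ then lies in $\mathcal I=[-N,N]$.

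Coefficients $\alpha$ with fitted values $z=K\alpha$ are optimal when each $z_i$ minimizes $\ell_i(u)+\alpha_iu$. We relax this condition with the tilted densities
\begin{equation}
p_i(u)\propto\exp[-\beta\{\ell_i(u)+\alpha_iu\}],\qquad u\in\mathcal I,
\label{equ:tilted}
\end{equation}
where $\beta>0$. Let $\mu_i$ and $\sigma_i$ be the mean and standard deviation of $p_i$, viewed as functions of $(\alpha_i,\beta)$. We increase $\beta$ while keeping all standardized residuals $\zeta_i=(z_i-\mu_i)/\sigma_i$ small. This relaxation follows the entropic barrier of Bubeck and Eldan \cite{bubeck}. It needs no smoothness of the losses.

\begin{lemma}[Properties of a tilted density]
\label{lemma:tilted}
Drop the index $i$ in (\ref{equ:tilted}), and let $B=\max\{1,\beta(1+|\alpha|)\}$.
\begin{enumerate}
\item[(i)] We have
\[
\frac{\partial\mu}{\partial\alpha}=-\beta\sigma^2,\quad
\Big|\frac{\partial\log\sigma}{\partial\alpha}\Big|\le5\beta\sigma,\quad
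\Big|\frac{\partial\mu}{\partial\log\beta}\Big|\le\sigma,\quad
\Big|\frac{\partial\log\sigma}{\partial\log\beta}\Big|\le5 .
\]
\item[(ii)] If $|z-\mu|\le\sigma/50$, then $z\in\mathcal I$ and $\ell(z)+\alpha z\le\ell(u)+\alpha u+4/\beta$ for all $u\in\mathcal I$.
\item[(iii)] We have $1/(15B)\le\sigma\le N$. For $0<\delta'\le1/2$, both $\mu$ and $\sigma$ can be computed to within $\delta'\sigma$ in $\{\log(4BN)/\delta'\}^{\cO(1)}$ operations.
\end{enumerate}
\end{lemma}

The method runs in continuous time $t\in[0,t_*]$ with $\beta=\beta_0e^t$. Its parameters are
\begin{gather*}
\kappa=1000\log\Xi,\qquad \delta=\frac1{100\kappa},\qquad R=6000\kappa^2,\\
\beta_0=\frac1{15\kappa N^2},\qquad t_*=\log\frac{\Xi}{\beta_0},\qquad n_*=\lceil40RNt_*\rceil .
\end{gather*}
We use the filter with $\lambda=\Xi^{-C_0-1}$ and $\eta=\Xi^{-C_1}$, for absolute constants $C_0$ and $C_1$ chosen in Appendix B. Note that $n_*=\cO(N\log^3\Xi)$.

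Each input carries a Gaussian pseudo-observation $y_i+tb_i$ with variance $V_i$, in the spirit of expectation propagation \cite{minka}. The iterate is defined implicitly by
\begin{equation}
\alpha(t)=(K+\Lambda)^{-1}(y+tb),\qquad z(t)=K\alpha(t)=y+tb-\Lambda\alpha(t).
\label{equ:path}
\end{equation}
The algorithm has access to entries of the approximations
\begin{equation}
\hat\alpha=Xy+tXb,\qquad \hat z=y+tb-\Lambda\hat\alpha .
\label{equ:hat}
\end{equation}
To \emph{refresh} index $i$ at time $t$, it applies Lemma \ref{lemma:tilted}(iii) at $(\hat\alpha_i,\beta)$ with $\delta'=\delta/20$. Calling the results $\bar\mu_i$ and $\bar\sigma_i$, it then stores
\begin{equation}
\begin{gathered}
\bar\beta_i=\beta,\qquad \bar\zeta_i=(\hat z_i-\bar\mu_i)/\bar\sigma_i,\qquad s_i=\sinh(\kappa\bar\zeta_i),\qquad w_i=\bar\beta_i^2\bar\sigma_i^2,\\
V_i=\bar\beta_i\bar\sigma_i^2,\qquad b_i=-\bar\sigma_is_i,\qquad y_i=\hat z_i+V_i\hat\alpha_i-tb_i .
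\end{gathered}
\label{equ:refresh}
\end{equation}
The choice of $y_i$ leaves the iterate essentially where it is, and the drift $b_i$ pushes $\zeta_i$ toward zero. Index $i$ is refreshed at random times, at the rate
\begin{equation}
\rho_i=R\{1+s_i^2+w_i(Xb)_i^2\}.
\label{equ:rate}
\end{equation}
Thus a coordinate that moves quickly is refreshed often. Between refreshes, the iterate moves on a straight line and all rates are constant, so Algorithm \ref{alg:path} simulates the process exactly.

\begin{algorithm}[t]
\caption{Path following by random refreshes}
\label{alg:path}
\begin{algorithmic}[1]
\Input{The inputs, the kernel, $1$-Lipschitz convex losses and $\varepsilon$.}
\State Set $t=0$ and refresh every index with $\hat\alpha_i=\hat z_i=0$. Build two copies of the structure in Lemma \ref{lemma:dynamic}, one for $y$ and one for $b$.
\State Draw a standard exponential variable and add its value, divided by $\sum_j\rho_j$, to $t$. If $t\ge t_*$, set $t=t_*$ and stop.
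\State Draw $i$ with probability proportional to $\rho_i$. Compute $\hat\alpha_i$ and $\hat z_i$ by (\ref{equ:hat}), refresh $i$ by (\ref{equ:refresh}), update both structures, and return to Step 2. Abort if this step is reached for the $n_*$th time, or as soon as it produces $|\hat\alpha_i|>1/\lambda$ or $V_i\notin[\lambda,1/\lambda]$.
\Output{$\hat\alpha$ from (\ref{equ:hat}), and the number $\frac12\hat\alpha^T\hat z+\sum_i\ell_i(\hat z_i)$.}
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Path following with a nearly linear number of refreshes]
\label{lemma:path}
With probability at least $1-\Xi^{-100}$, Algorithm \ref{alg:path} does not abort, and $|\zeta_i(t)|\le1/50$ for all $i$ and all $t\le t_*$.
\end{lemma}

At time $t_*$ we have $\beta=\Xi$, and Lemma \ref{lemma:tilted}(ii) bounds the excess objective by $4N/\Xi=\varepsilon/5$. Since each refresh has polylogarithmic cost, Theorem \ref{thm:main} follows; the details are in Appendix B.

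The proof of Lemma \ref{lemma:path} uses the potential $\sum_i\cosh(\kappa\zeta_i)$. This potential and its tolerance of outdated weights come from robust interior point methods \cite{cls,lsz}. Storing the iterate implicitly on a tree and finding fast coordinates by sampling is due to Dong, Lee and Ye \cite{dly}, who treat linear programs of small treewidth, and is also used in \cite{gsz}. Here the tree is supplied by the filter, although $K$ has neither small treewidth nor small rank. Exact simulation of an optimization flow by exponential clocks appears, for gradient methods, in \cite{even}.

\section{Results for standard kernels and support vector machines}
\label{sec:standard}

\subsection{Mat\'ern and rational quadratic kernels}

For $\nu>0$ and $\varrho=\|x-x'\|/\gamma$, the Mat\'ern and rational quadratic kernels are
\begin{equation}
\frac{2^{1-\nu}}{\Gamma(\nu)}\varrho^\nu\mathcal K_\nu(\varrho)\qquad\text{and}\qquad(1+\varrho^2)^{-\nu},
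\label{equ:standard}
\end{equation}
where $\mathcal K_\nu$ is the modified Bessel function of the second kind. The Laplace kernel $e^{-\varrho}$ is the Mat\'ern kernel with $\nu=1/2$.

\begin{corollary}[Standard kernels]
\label{cor:kernels}
For the Gaussian kernel and both kernels in (\ref{equ:standard}), with any bandwidth $\gamma>0$, the conclusions of Theorem \ref{thm:main} hold at a cost of $N(d\log\Xi)^{\cO(d)}$ operations. The constant in the exponent depends only on $\nu$.
\end{corollary}

If $\log\Xi$ is polylogarithmic in $N$, this cost is $N^{1+o(1)}$ for all $d=o(\log N/\log\log N)$. The range therefore ends within about a factor $\log\log N$ of the dimensions where the conditional quadratic lower bounds of \cite{backurs,gsz} apply.

\subsection{Support vector machines with an intercept}

The usual soft-margin SVM includes an unpenalized intercept $a\in\R$ and minimizes
\begin{equation}
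\frac12\|f\|^2_{\mathcal H}+A\sum_{i=1}^N\max[0,1-\chi_i\{f(x_i)+a\}].
\label{equ:svm}
\end{equation}

\begin{corollary}[Soft-margin SVM]
\label{cor:svm}
For the kernels of Corollary \ref{cor:kernels} and $0<\varepsilon\le A^2$, a pair $(f,a)$ within $\varepsilon$ of the minimum of (\ref{equ:svm}) can be computed, with probability at least $1-(20N)^{-100}$, in $N[d\log\{20N(1+A)^2/\varepsilon\}]^{\cO(d)}$ operations.
\end{corollary}

\section{Concluding remarks}

Several questions remain. First, our results are worst-case operation counts in exact real arithmetic. The constants and logarithmic exponents are large, we have not analyzed rounding errors, and we make no claim about practical speed. Second, randomness enters only through the refresh schedule, and a deterministic schedule may exist. Third, Section \ref{sec:convex} uses only that $K$ is positive semidefinite with entries bounded by one, together with Lemmas \ref{lemma:accuracy} and \ref{lemma:dynamic}. Providing these operations for nonstationary or matrix-valued kernels would widen the scope of the method. Finally, the complexity for dimensions between $\log N/\log\log N$ and $\log N$ is not determined here.

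\appendix
\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A. Proofs for Section \ref{sec:IKF}}

Since $e^L\ge8N/(\lambda\eta)$, we have $L>2$, and $H$ exceeds each of $2/\lambda$, $\lambda^{-1}+2N+1$, $3N(4/3)^d$ and $2e^6$. Local coordinates satisfy $\|u\|_\infty\le1/2$. Hence each row of $B_k$ has squared norm at most $(4/3)^d$, and $\|B_k\|^2\le H$.

\begin{proof}[Proof of Lemma \ref{lemma:decay}]
Let $\|\omega\|_1\le2/h_k$. Let $C$ be the matrix of one Gaussian term of level at most $k$, with unit weight and bandwidth $\gamma$. By (\ref{equ:scale}), $\tau=\gamma\|\omega\|\le1/(2L^{1/2})$. For a standard normal vector $\xi\in\R^d$, completing the square gives
\[
\exp\Big(-\frac{\|x\|^2}{2\gamma^2}+\omega^Tx\Big)=e^{\tau^2/2}\,\mathbb E\exp\{\mathrm i\,\xi^T(x/\gamma-\gamma\omega)\}.
\]
The entries of $D_\omega CD_\omega^{-1}$ are therefore at most $e^{\tau^2/2}\le2$, which gives the bound on $\wn{S}{a}$. For $v\in\R^N$, the same identity gives
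\[
v^TD_\omega CD_\omega^{-1}v=e^{\tau^2/2}\,\mathbb E\Big[\Big|\sum_jv_je^{\mathrm i\xi^Tx_j/\gamma}\Big|^2\cos(\gamma\xi^T\omega)\Big].
\]
The squared modulus is at most $N\|v\|^2$. The cosine is negative only if the $\mathcal N(0,\tau^2)$ variable $\gamma\xi^T\omega$ exceeds $\pi/2$ in absolute value, which has probability at most $e^{-\pi^2L/2}\le e^{-4L}$. So the quadratic form is at least $-2Ne^{-4L}\|v\|^2\ge-\lambda\|v\|^2/4$.

The weights $\pi_j$ sum to at most one, and $D_\omega$ commutes with $\Lambda$. For $\|\omega\|_1\le a$ we obtain
\[
v^TD_\omega SD_\omega^{-1}v\ge(\lambda-\lambda/4-\lambda/4)\|v\|^2 .
\]
Thus $S$ is invertible and $\|D_\omega S^{-1}D_\omega^{-1}\|\le2/\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:basis}]
Write $h=h_k$. In the local coordinates $(u,u')$ of two cubes, $c_k$ is entire on $\mathbb C^{2d}$. On the closed unit polydisc, each coordinate of $x-x'$ has imaginary part at most $2h$ in absolute value. Each univariate Gaussian factor then has modulus at most $\exp(2h^2/\gamma_j^2)\le e^{512L}$, so $|c_k|\le e^{512dL}$. By Parseval's identity, the sequence of Taylor coefficients has Euclidean norm at most $e^{512dL}$. There are at most $N^2$ blocks, so $\|W_k\|_F\le Ne^{512dL}\le H$.

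Suppose that $x_i$ and $x_j$ lie in cubes at distance at most one. Every omitted monomial has some exponent at least $r$, so the truncation error is at most $e^{512dL}\,2d\,4^d\,2^{-r}$. The weight $e^{2\|x_i-x_j\|_\infty/h}$ is at most $e^4$. The weighted error is therefore at most $H2^{-r}\le e^{-6L}$.

Otherwise $l=\|x_i-x_j\|_\infty/h\ge1$ and the approximation is zero. By (\ref{equ:scale}), the weighted error is at most $\exp(-8Ll^2+2l)\le e^{-6L}$. Now apply (\ref{equ:entries}) and $N\le e^L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:accuracy}]
Define the symmetric matrices
\[
X_0=\Lambda^{-1},\qquad X_k=X_{k-1}-X_{k-1}B_kZ_kB_k^TX_{k-1},\qquad X=X_J.
\]
Since $B_{k+1}=B_kG_k$, induction on (\ref{equ:filter}) gives $M_k=B_k^TX_{k-1}B_k$ and $g_k=B_k^TX_{k-1}y$. Hence, for every vector $\vartheta$,
\[
X_k(y-B_k\vartheta)=X_{k-1}\big[y-B_k\{\vartheta+Z_k(g_k-M_k\vartheta)\}\big].
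\]
Apply this with $\vartheta=0$ for $k=J$ and with $\vartheta=G_k\theta_{k+1}$ for $k<J$. It gives $Xy=\Lambda^{-1}(y-B_1\theta_1)$.

We prove by induction that $X_k$ is invertible and
\begin{equation}
\wn{X_k^{-1}-\Sigma_k}{1/h_k}\le2ke^{-5L}.
\label{equ:induction}
\end{equation}
The case $k=0$ is trivial. Since $J\le L$, the right side is always at most $e^{-4L}\le\lambda/4$. Assume (\ref{equ:induction}) for $k-1$, and drop the index $k$ from $B,W,M,Z,\tilde Z$ and $h$. Lemma \ref{lemma:decay} gives $\wn{X_{k-1}}{4/h}\le H$. Put $S=X_{k-1}^{-1}+BWB^T$. By Lemma \ref{lemma:basis},
\begin{equation}
\wn{S-\Sigma_k}{2/h}\le(2k-1)e^{-5L}.
\label{equ:S}
\end{equation}
By Lemma \ref{lemma:decay}, $Y=S^{-1}$ exists, and $\wn{S}{2/h}$ and $\wn{Y}{2/h}$ are at most $H$.

\emph{The exact gain.} Let $E=I+WM$. The identities $X_{k-1}-Y=X_{k-1}BWB^TY=YBWB^TX_{k-1}$ imply
\begin{gather*}
E^{-1}=I-WB^TYB,\qquad Z^*:=E^{-1}W=W-(BW)^TY(BW),\\
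Y=X_{k-1}-X_{k-1}BZ^*B^TX_{k-1}.
\end{gather*}
In particular, $E$ is invertible, so (\ref{equ:gain}) has a unique solution. Also $Z^*$ is symmetric, and $\|E\|,\|E^{-1}\|\le1+H^3\le H^4$.

The row block $(BW)_{iQ}$ vanishes unless $x_i$ is within $3h/2$ of the center of $Q$ in the maximum norm, and $\sum_i\|(BW)_{iQ}\|\le H^2$. Moreover, $|Y_{ij}|\le He^{-2\|x_i-x_j\|_\infty/h}$ by (\ref{equ:entries}). With $l=\dist(Q,Q')$, it follows that
\begin{equation}
\|Z^*_{QQ'}\|_F\le He^{2-2l}+H^5e^{6-2l}\le H^6e^{-2l}.
\label{equ:Zdecay}
\end{equation}

\emph{The banded gain.} Block column $Q$ of $\tilde Z$ minimizes $\|E(\tilde Z_{\cdot Q}-Z^*_{\cdot Q})\|_F$. The truncation of $Z^*_{\cdot Q}$ to distance $r$ is a competitor, so
\[
\|\tilde Z_{\cdot Q}-Z^*_{\cdot Q}\|_F\le\|E^{-1}\|\,\|E\|\,N^{1/2}H^6e^{-2r}\le H^{15}e^{-2r}.
\]
By the symmetry of $Z^*$, every block of $Z-Z^*$ obeys the same bound. Using this for $l\le r$ and (\ref{equ:Zdecay}) for $l>r$, we get $\|(Z-Z^*)_{QQ'}\|_F\le H^{15}e^{-r-l}$ for all pairs of cubes.

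Points of $Q$ and $Q'$ are at most $(l+1)h$ apart in the maximum norm. So (\ref{equ:entries}) gives $\wn{B(Z-Z^*)B^T}{1/h}\le H^{16}e^{-r}$, and hence $\wn{X_k-Y}{1/h}\le H^{18}e^{-r}\le H^{-4}$. A Neumann series applied to $X_k=Y\{I+S(X_k-Y)\}$ shows that $X_k$ is invertible and
\[
\wn{X_k^{-1}-S}{1/h}\le2H^2H^{-4}\le e^{-5L}.
\]
Together with (\ref{equ:S}), this proves (\ref{equ:induction}).

Finally, Lemma \ref{lemma:decay} gives $\|X\|\le2/\lambda$. Therefore
\[
\|X-\Sigma^{-1}\|\le\|X\|\,\|X^{-1}-\Sigma\|\,\|\Sigma^{-1}\|\le2\lambda^{-2}e^{-4L}\le\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:dynamic}]
\emph{Storage.} The matrix $M_1$ is block diagonal. If $M_k$ is $r$-banded, then $M_k-M_kZ_kM_k$ is $3r$-banded, so $M_{k+1}$ is $r$-banded. We store $M_k$, $\tilde Z_k$ and $g_k$, indexed by sorted lists of cubes. Each block of $\tilde Z_k$, $M_{k+1}$ or $g_{k+1}$ is computed from level-$k$ blocks within distance $\cO(r)$. This involves matrices of order $\cO(r^2)^d$ and costs $(dL)^{\cO(d)}$ operations. There are at most $NJ$ cubes. By translation invariance, $W_k$ has at most $3^d$ distinct nonzero blocks. Their entries are sums of products of Taylor coefficients of Gaussians, and they cost $m(dL)^{\cO(d)}$ operations in total.

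\emph{The tree.} Join each cube to its parent. Add a balanced binary tree above the level-$J$ cubes. Below each level-$1$ cube, add a balanced binary tree whose leaves are the indices of its inputs. The resulting tree has depth $\cO(L)$, and each node has at most $4^d$ children.

For a level-$k$ cube $Q$, let $\xi_Q$ consist of the blocks of $\theta_k$ within distance $r$ of $Q$, followed by the constant $1$. Nodes above level $J$ have the scalar state $1$, and nodes below level $1$ copy the state of their parent. These states are not stored. The matrix $I-Z_kM_k$ is $2r$-banded. So by (\ref{equ:reverse}), $\xi_Q$ involves $\theta_{k+1}$ only at parents of cubes within $3r$ of $Q$, and these lie within $r$ of the parent of $Q$. Hence every non-root node $Q$ satisfies
\[
\xi_Q=T_Q\,\xi_{\mathrm{parent}(Q)}
\]
for a matrix $T_Q$ of order $(dL)^{\cO(d)}$ that is computed from nearby blocks. At leaf $i$, the output formula of Algorithm \ref{alg:IKF} reads $(Xy)_i=F_i\xi_i$, where the row vector $F_i$ depends only on $V_i$, $y_i$ and row $i$ of $B_1$.

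We store $T_Q$, $F_i$ and the matrices
\[
\Omega_i=w_iF_i^TF_i,\qquad \Omega_Q=\sum_{Q'\text{ child of }Q}T_{Q'}^T\Omega_{Q'}T_{Q'} .
\]
Then $\xi_Q^T\Omega_Q\xi_Q$ is the sum of $w_i(Xy)_i^2$ over the leaves below $Q$. For (ii), propagate the state from the root to leaf $i$. For (iii), read the total at the root, and descend by choosing each child $Q'$ with probability proportional to $\xi_{Q'}^T\Omega_{Q'}\xi_{Q'}$.

\emph{Updates.} When index $i$ changes, one block of $M_1$ and one of $g_1$ change, by one summand each. At each level, measure distances from the cube containing $x_i$. Suppose that all changed blocks of $M_k$ and $g_k$ have their indices within distance $2r$.

The problem for block column $Q$ in (\ref{equ:gain}) uses only block columns of $M_k$ within $r$ of $Q$. So only columns of $\tilde Z_k$ within $3r$ change, and the changed blocks of $Z_k$ have both indices within $4r$. The changed blocks of $M_k-M_kZ_kM_k$ and $g_k-M_kZ_kg_k$ then have their indices within $5r$. Since $\lceil5r/4\rceil\le2r$, the supposition holds at level $k+1$.

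The changed block rows of $I-Z_kM_k$ and $Z_kg_k$ lie within $4r$, so $T_Q$ changes only for cubes within $5r$. We recompute these blocks and at most $J(10r+1)^d$ transitions. We then recompute $F_i$, and $\Omega$ from the bottom up along the paths from leaf $i$ and from these cubes to the root. This takes $(dL)^{\cO(d)}$ operations.
\end{proof}

\renewcommand{\theequation}{B\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix B. Proofs for Section \ref{sec:convex}}

Let a real random variable $u$ have a log-concave density $p$ with mean $\mu$ and standard deviation $\sigma$. We use three published facts.
\begin{enumerate}
\item[(F1)] $\var\{\log p(u)\}\le1$ \cite{fmw}.
\item[(F2)] $p\le1/\sigma$, and each side of $\mu$ has probability at least $1/e$ \cite[Section 5]{lv}.
\item[(F3)] $\Pr(|u-\mu|>l\sigma)\le e^{1-l}$ for $l\ge0$ \cite[Section 5]{lv}. Integrating gives $\mathbb E(u-\mu)^4\le24e\,\sigma^4\le100\sigma^4$.
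\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lemma:tilted}]
Let $U(u)=\beta\{\ell(u)+\alpha u\}$.

(i) Let $\partial$ denote the derivative in $\alpha$ or in $\log\beta$. Then $\partial\mu=-\cov(u,\partial U)$ and $\partial(\sigma^2)=-\cov\{(u-\mu)^2,\partial U\}$. In the first case $\partial U=\beta u$, which has standard deviation $\beta\sigma$. In the second case $\partial U=U$, which has standard deviation at most one by (F1). The Cauchy--Schwarz inequality and (F3) give the claims.

(ii) By (F2), each side of $z$ has probability at least $1/e-1/50>1/3$, so $z\in\mathcal I$. By unimodality, $p\le p(z)$ on one of these sides. Chebyshev's inequality bounds the probability of that side by $6\sigma p(z)+1/9$. Hence $p(z)\ge1/(27\sigma)\ge e^{-4}\max p$, that is, $U(z)\le\min_{\mathcal I}U+4$.

(iii) Clearly $\sigma\le N$. Since $U$ is $B$-Lipschitz, $p\ge e^{-1}\max p$ on an interval of length $1/B$, so $\max p\le eB$. Chebyshev's inequality gives $3/4\le4\sigma\max p$, and thus $\sigma\ge1/(15B)$.

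For the computation, let $\delta_1$ be a small absolute multiple of $\delta'$. Ternary search brackets a minimizer of $U$ in an interval of length at most $\delta_1/B$, and $U$ is monotone on each side of this interval. Moving outward, use bisection to cut off successive intervals on which $U$ rises by between $\delta_1/2$ and $\delta_1$. Stop at the end of $\mathcal I$, where the last rise may be smaller, or once the total rise exceeds a threshold $D$. This gives $\cO(D/\delta_1)$ intervals, each found with $\cO\{\log(BN/\delta_1)\}$ evaluations.

Let $\tilde p$ equal the left endpoint value of $p$ on each of these intervals, including the bracket, and zero elsewhere. It is known up to a constant factor. We have
\[
\int_{\mathcal I}|\tilde p-p|\Big\{1+\frac{(u-\mu)^2}{\sigma^2}\Big\}du\le2(e^{\delta_1}-1)+2N\,eB\,e^{-D}\{1+(30NB)^2\},
\]
which is at most $5\delta_1$ for some $D=\cO\{\log(BN/\delta_1)\}$. So the moments of $(u-\mu)/\sigma$ of orders zero, one and two change by at most $5\delta_1$. The mean and standard deviation of the normalized step function $\tilde p$ are explicit, and they are within $\cO(\delta_1)\sigma$ of $\mu$ and $\sigma$.
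\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:path}]
Here $\mu_i$, $\sigma_i$ and $\zeta_i$ refer to the exact path (\ref{equ:path}), taken to be right-continuous. Since $\Xi\ge20N$, we have
\[
1\le t_*\le6\log\Xi\le\kappa\le\Xi^4,\qquad n_*\le\Xi^{18},\qquad \delta\le10^{-5}.
\]
Define
\[
\Delta_i=\max\big\{|\log(\bar\beta_i/\beta)|,\ |\log(\bar\sigma_i/\sigma_i)|,\ |\bar\zeta_i-\zeta_i|\big\}.
\]
Call a state \emph{good} if $|\zeta_i|\le1/50$ and $\Delta_i\le\delta$ for all $i$.

\emph{Step 1: the initial state.} At time zero, $y=\alpha=z=0$. For $\alpha_i=0$, the mean $\mu_i$ vanishes at $\beta=0$, and $|\partial\mu_i/\partial\beta|=|\cov\{u,\ell_i(u)\}|\le N^2$. Also $\sigma_i\ge1/15$ at $\beta_0$. Therefore $|\zeta_i|\le15N^2\beta_0=1/\kappa$. The accuracy $\delta'=\delta/20$ gives $\Delta_i\le\delta/8$. So the initial state is good.

\emph{Step 2: sizes in a good state.} Apply Lemma \ref{lemma:tilted}(ii) with $u=-N\,\mathrm{sign}(\alpha_i)$. It gives $N|\alpha_i|+\alpha_iz_i\le2N+4/\beta$. Summing over $i$ and using $\alpha^Tz=\alpha^TK\alpha\ge0$, we obtain
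\begin{equation}
\|\alpha\|_1\le2N+4/\beta .
\label{equ:alpha}
\end{equation}
Moreover, $\beta_0\le\beta\le\Xi$ and $|s_i|\le e^{\kappa(1/50+\delta)}\le2\Xi^{20}$. By Lemma \ref{lemma:tilted}(iii) and (\ref{equ:refresh}), there is an absolute constant $C_0$ such that $\|\alpha\|_1$, $\sigma_i^{\pm1}$, $V_i^{\pm1}$, $w_i$ and $|b_i|$ are at most $\Xi^{C_0}$ in every good state. This fixes $\lambda=\Xi^{-C_0-1}$.

\emph{Step 3: the error of the filter.} Call a quantity \emph{negligible} if it is at most $\eta\Xi^{C}$, where $C$ is an absolute constant that does not depend on $C_1$. In a good state, Lemma \ref{lemma:accuracy} shows that
\[
\|\hat\alpha-\alpha\|\le\eta\|(K+\Lambda)\alpha\|,\qquad \|\hat z-z\|=\|\Lambda(\hat\alpha-\alpha)\|,\qquad \|Xb-\dot\alpha\|\le\eta\|b\|
\]
are negligible. By Lemma \ref{lemma:tilted}(i) and $\sigma_j\le N$, the functions $\mu_j$ and $\log\sigma_j$ are $5\Xi N^2$-Lipschitz in $\alpha_j$ on all of $\R$. So using $(\hat\alpha_i,\hat z_i)$ in place of $(\alpha_i,z_i)$ changes $\mu_i$, $\log\sigma_i$ and $\zeta_i$ negligibly. For large $C_1$, the new variance $V_i'$ is within a factor two of the old variance $V_i$, and neither range condition in Algorithm \ref{alg:path} causes an abort.

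After the refresh, the old $\alpha$ satisfies every row of the new system (\ref{equ:path}) except row $i$. There the residual is
\[
\hat z_i+V_i'\hat\alpha_i-z_i-V_i'\alpha_i=(V_i'-V_i)(\hat\alpha_i-\alpha_i).
\]
The inverse of the new system matrix has norm at most $1/\lambda$. Thus the jumps of $\alpha$, $z$, $\log\sigma_j$ and $\zeta_j$ are all negligible.

Put $v_j=\beta\sigma_j\dot\alpha_j$ and $\hat v_j=w_j^{1/2}(Xb)_j$. We choose $C_1$ so large that the following hold in every good state.
\begin{enumerate}
\item[(a)] $|\hat v_j-v_j|\le0.01|v_j|+0.1$ for all $j$.
\item[(b)] A refresh of $i$ changes every $\zeta_j$ and $\log\sigma_j$ by at most $\delta/(4n_*)$, and leaves $\Delta_i\le\delta/4$.
\item[(c)] $\|\hat\alpha-\alpha\|_1\le1/2$. With $f_\alpha=\sum_i\alpha_ic(\cdot,x_i)$, both $P(f_{\hat\alpha})$ and $\frac12\hat\alpha^T\hat z+\sum_i\ell_i(\hat z_i)$ are within $\varepsilon/2$ of $P(f_\alpha)$.
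\end{enumerate}

\emph{Step 4: motion between refreshes.} Suppose that the state is good. Since $(K+\Lambda)\dot\alpha=b$ and $K$ is positive semidefinite, $\dot\alpha^T\Lambda\dot\alpha\le\dot\alpha^Tb$. Hence $\|\Lambda^{1/2}\dot\alpha\|\le\|\Lambda^{-1/2}b\|$. We also have $v_i^2\le e^{3\delta}\beta V_i\dot\alpha_i^2$ and $\beta b_i^2/V_i\le e^{\delta}s_i^2$. Therefore
\begin{equation}
\|v\|\le1.01\|s\|.
\label{equ:energy}
\end{equation}

By Lemma \ref{lemma:tilted}(i), $|\dot\mu_i/\sigma_i+v_i|\le1$ and $|\dot\sigma_i/\sigma_i|\le5(1+|v_i|)$. Using $\dot z_i=b_i-V_i\dot\alpha_i$, we find
\[
\dot\zeta_i=-\frac{\bar\sigma_i}{\sigma_i}s_i+\Big(1-\frac{V_i}{\beta\sigma_i^2}\Big)v_i-\Big(\frac{\dot\mu_i}{\sigma_i}+v_i\Big)-\zeta_i\frac{\dot\sigma_i}{\sigma_i},
\]
so that
\begin{equation}
|\dot\zeta_i+s_i|\le0.01|s_i|+0.11|v_i|+1.1 .
\label{equ:zetadot}
\end{equation}
By (\ref{equ:energy}), $\|\dot\zeta+s\|\le0.13\|s\|+1.1N^{1/2}$.

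Let $\Phi=\sum_i\cosh(\kappa\zeta_i)$. Since $\kappa|\bar\zeta_i-\zeta_i|\le0.01$,
\[
|\sinh(\kappa\zeta_i)-s_i|\le(e^{0.01}-1)\cosh(\kappa\bar\zeta_i)\le0.02(1+|s_i|).
\]
The Cauchy--Schwarz inequality now gives
\begin{align}
\dot\Phi/\kappa&\le-\|s\|^2+\|s\|\big(0.13\|s\|+1.1N^{1/2}\big)+0.02\big(N^{1/2}+\|s\|\big)\big(1.13\|s\|+1.1N^{1/2}\big)\notag\\
&\le-0.8\|s\|^2+1.2N^{1/2}\|s\|+0.1N\ \le\ -\tfrac12\|s\|^2+2N.
\label{equ:Phidot}
\end{align}

Next we compare speeds with rates. By (a), $1+|s_i|+|v_i|\le3(1+s_i^2+\hat v_i^2)=3\rho_i/R$. With (\ref{equ:zetadot}), this gives
\begin{equation}
\max\big\{|\dot\beta/\beta|,\ |\dot\sigma_i/\sigma_i|,\ |\dot\zeta_i|\big\}\le15\rho_i/R .
\label{equ:speed}
\end{equation}
By (a) and (\ref{equ:energy}), $\|\hat v\|^2\le3\|s\|^2+N$. Hence
\begin{equation}
\sum_i\rho_i\le R(2N+4\|s\|^2).
\label{equ:total}
\end{equation}

\emph{Step 5: integration.} Let $\tau$ be the smallest of $t_*$, the time of an abort, and the infimum of the times at which the state is not good. The conditions for a good state are closed. So every refresh in $(0,\tau]$ starts from a good state, and there are fewer than $n_*$ of them. By (b), each multiplies $\Phi$ by at most $\exp\{1/(400n_*)\}$. Step 1 gives $\Phi(0)\le2N$. Thus (\ref{equ:Phidot}) yields, for $t\le\tau$,
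\[
\Phi(t)+\frac\kappa2\int_0^t\|s\|^2\le e^{1/400}(2N+2\kappa Nt_*)\le3\kappa Nt_* .
\]
We draw two conclusions, using $6\kappa Nt_*\le\Xi^9$ for the first and (\ref{equ:total}) for the second:
\begin{equation}
\max_i|\zeta_i(t)|\le\frac{\log(6\kappa Nt_*)}{\kappa}<\frac1{100}\quad(t\le\tau),\qquad
\int_0^\tau\sum_i\rho_i\le26RNt_* .
\label{equ:integrated}
\end{equation}
These bounds hold for every outcome of the random draws.

\emph{Step 6: the random draws.} By Step 3, an abort at time $\tau$ can only be caused by the count $n_*$. In that case, the first $n_*$ exponential variables drawn by the algorithm sum to $\int_0^\tau\sum_i\rho_i\le26RNt_*$. By the Chernoff bound, this has probability at most $e^{26RNt_*}2^{-n_*}\le e^{-RNt_*}\le e^{-\kappa}$.

Because the exponential distribution has no memory, the refreshes have the same law as in the following scheme. At each of its refreshes, index $i$ receives an independent standard exponential budget. It spends the budget at rate $\rho_i$ and is refreshed when the budget runs out. At most $N+n_*$ budgets are drawn. So with probability at least $1-(N+n_*)e^{-\kappa}$, the integral of $\rho_i$ since the last refresh of $i$ never exceeds $\kappa$, for any $i$. On this event, (b) and (\ref{equ:speed}) give
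\[
\Delta_i(t)\le\frac\delta4+\frac{15\kappa}{R}+n_*\frac{\delta}{4n_*}=\frac{3\delta}4\qquad(t\le\tau).
\]
The three terms are the error just after the last refresh of $i$, the continuous motion since then, and the jumps caused by other refreshes.

Outside an event of probability at most $(N+n_*+1)e^{-\kappa}\le\Xi^{-100}$, there is thus no abort at $\tau$, and by (\ref{equ:integrated}) all conditions for a good state hold strictly at $\tau$. If $\tau<t_*$, right-continuity would keep the state good, with no abort, for a short time after $\tau$. This contradicts the definition of $\tau$. Hence $\tau=t_*$ and all states are good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Work on the event of the preceding proof, on which the final state is good. Let $\alpha=\alpha(t_*)$, $f=f_\alpha$ and $z_i^*=f^*(x_i)\in\mathcal I$. By convexity and the reproducing property,
\[
\tfrac12\|f\|^2_{\mathcal H}-\tfrac12\|f^*\|^2_{\mathcal H}\le\langle f,f-f^*\rangle_{\mathcal H}=\sum_i\alpha_i(z_i-z_i^*).
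\]
Lemma \ref{lemma:tilted}(ii) with $\beta=\Xi$ then gives
\[
P(f)-P(f^*)\le\sum_i\{\ell_i(z_i)+\alpha_iz_i-\ell_i(z^*_i)-\alpha_iz_i^*\}\le4N/\Xi=\varepsilon/5 .
\]
Both accuracy claims follow from (c). The bound $\|\hat\alpha\|_1\le3N$ follows from (c) and (\ref{equ:alpha}).

It remains to count operations. We keep the numbers $1+s_i^2$ in a binary tree of partial sums. Together with Lemma \ref{lemma:dynamic}(iii) for the vector $b$, this lets us evaluate $\sum_j\rho_j$ and draw from the rates (\ref{equ:rate}). The algorithm makes $\cO(n_*)=\cO(N\log^3\Xi)$ calls to Lemma \ref{lemma:dynamic}, with $L=\cO(J+\log\Xi)$. It makes as many calls to Lemma \ref{lemma:tilted}(iii), each costing $(\log\Xi)^{\cO(1)}$. The abort rules enforce these bounds for every outcome.
\end{proof}

\section*{Appendix C. Proofs for Section \ref{sec:standard}}

\begin{proof}[Proof of Corollary \ref{cor:kernels}]
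The Gaussian kernel is covered by Theorem \ref{thm:main}. For the others we discretize a scale mixture, as in \cite{beylkin}. Both kernels in (\ref{equ:standard}) equal $\int_\R\phi(u)\,du$, where
\[
\Gamma(\nu)\phi(u)=\exp(\nu u-e^u-e^{-u}\varrho^2/4)\qquad\text{or}\qquad\Gamma(\nu)\phi(u)=\exp(\nu u-e^u-e^{u}\varrho^2),
\]
respectively. We use \cite[Theorem 5.1]{tw}: if $\phi$ is analytic in the strip $|\mathrm{Im}\,u|<a$, tends to zero uniformly at its ends, and has $L^1$ norm at most $M$ on each horizontal line, then the trapezoidal rule with step $h$ has error at most $2M/(e^{2\pi a/h}-1)$.

On the strip with $a=\pi/3$, we have $\Gamma(\nu)|\phi(u)|\le\exp(\nu\,\mathrm{Re}\,u-e^{\mathrm{Re}\,u}/2)$ for all $\varrho$, so $M=2^\nu$ is admissible. Let $\eta'=\varepsilon/(32N^2A^2)$. Take $1/h$ and a cutoff for $|u|$ to be large multiples of $\log(1/\eta')$, depending on $\nu$, and normalize the weights to sum to one. This gives a kernel $\tilde c$ of the form (\ref{equ:c}) with $\sup|c-\tilde c|\le\eta'$, $m=\cO(\log^2\Xi)$ and $J=\cO(\log\Xi)$.

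As a function of the coefficients, the objective is $\frac12\alpha^TK\alpha+\sum_i\ell_i\{(K\alpha)_i\}$. On the ball $\|\alpha\|_1\le3NA$, replacing $c$ by $\tilde c$ changes it by at most $(9/2+3)N^2A^2\eta'\le\varepsilon/4$. This ball contains minimizers for both kernels, as well as the output of Theorem \ref{thm:main}. It therefore suffices to apply that theorem to $\tilde c$ with accuracy $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:svm}]
Let $\psi(a)$ be the minimum of (\ref{equ:svm}) over $f$. This function is convex and $NA$-Lipschitz. For each $a$, the minimizing $f$ satisfies $|f(x_i)|\le NA$. Clipping $a$ to $[-NA-1,NA+1]$ then increases no loss, so $\psi$ attains its minimum on this interval.

Run $n=\cO[\log\{20N(1+A)^2/\varepsilon\}]$ rounds of ternary search, until the interval has length at most $\varepsilon/(4NA)$. Evaluate $\psi$ by Corollary \ref{cor:kernels} with accuracy $\varepsilon'=\varepsilon/(8n)$. Suppose that the test points are $a_1<a_2$ and the last third is discarded; the other case is symmetric. Then $\psi(a_1)\le\psi(a_2)+2\varepsilon'$, and convexity gives $\psi\ge\psi(a_2)-2\varepsilon'$ on the discarded third. So each round raises the minimum over the interval by at most $2\varepsilon'$.

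A final solve at any remaining point has excess at most $2n\varepsilon'+\varepsilon/4+\varepsilon'\le\varepsilon$. Each of the $2n+1$ calls fails with probability at most $(160Nn)^{-100}$, and a union bound completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{afm} N. Angleitner, M. Faustmann and J. M. Melenk. $\mathcal H$-inverses for RBF interpolation. arXiv:2109.05763, 2021.
\bibitem{backurs} A. Backurs, P. Indyk and L. Schmidt. On the fine-grained complexity of empirical risk minimization: kernel methods and neural networks. In \emph{NeurIPS}, 2017.
\bibitem{beylkin} G. Beylkin and L. Monz\'on. Approximation by exponential sums revisited. \emph{Appl. Comput. Harmon. Anal.}, 28:131--149, 2010.
\bibitem{bubeck} S. Bubeck and R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. In \emph{COLT}, 2015.
\bibitem{chou} K. C. Chou, A. S. Willsky and A. Benveniste. Multiscale recursive estimation, data fusion, and regularization. \emph{IEEE Trans. Automat. Control}, 39:464--478, 1994.
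\bibitem{cls} M. B. Cohen, Y. T. Lee and Z. Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.
\bibitem{combes} J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.}, 34:251--270, 1973.
\bibitem{cortes} C. Cortes and V. Vapnik. Support-vector networks. \emph{Mach. Learn.}, 20:273--297, 1995.
\bibitem{demko} S. Demko, W. F. Moss and P. W. Smith. Decay rates for inverses of band matrices. \emph{Math. Comp.}, 43:491--499, 1984.
\bibitem{dly} S. Dong, Y. T. Lee and G. Ye. A nearly-linear time algorithm for linear programs with small treewidth: a multiscale representation of robust central path. In \emph{STOC}, 2021.
\bibitem{even} M. Even, R. Berthier, F. Bach, N. Flammarion, P. Gaillard, H. Hendrikx, L. Massouli\'e and A. Taylor. A continuized view on Nesterov acceleration for stochastic gradient descent and randomized gossip. arXiv:2106.07644, 2021.
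\bibitem{fanggu} X. Fang and M. Gu. The inverse Kalman filter. arXiv:2407.10089, 2024.
\bibitem{fine} S. Fine and K. Scheinberg. Efficient SVM training using low-rank kernel representations. \emph{J. Mach. Learn. Res.}, 2:243--264, 2001.
\bibitem{fmw} M. Fradelizi, M. Madiman and L. Wang. Optimal concentration of information content for log-concave densities. In \emph{High Dimensional Probability VII}, pages 45--60, 2016.
\bibitem{gines} D. Gines, G. Beylkin and J. Dunn. LU factorization of non-standard forms and direct multiresolution solvers. \emph{Appl. Comput. Harmon. Anal.}, 5:156--201, 1998.
\bibitem{greengard} L. Greengard and J. Strain. The fast Gauss transform. \emph{SIAM J. Sci. Stat. Comput.}, 12:79--94, 1991.
\bibitem{grote} M. J. Grote and T. Huckle. Parallel preconditioning with sparse approximate inverses. \emph{SIAM J. Sci. Comput.}, 18:838--853, 1997.
\bibitem{gsz} Y. Gu, Z. Song and L. Zhang. Faster algorithms for structured linear and kernel support vector machines. In \emph{ICLR}, 2025.
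\bibitem{huang} B. Huang, Z. Song, O. Weinstein, J. Yin, H. Zhang and R. Zhang. A dynamic low-rank fast Gaussian transform. arXiv:2202.12329, 2022.
\bibitem{jiang} S. Jiang and L. Greengard. A dual-space multilevel kernel-splitting framework for discrete and continuous convolution. \emph{Comm. Pure Appl. Math.}, 78, 2025.
\bibitem{lsz} Y. T. Lee, Z. Song and Q. Zhang. Solving empirical risk minimization in the current matrix multiplication time. In \emph{COLT}, 2019.
\bibitem{lv} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 30:307--358, 2007.
\bibitem{minka} T. P. Minka. Expectation propagation for approximate Bayesian inference. In \emph{UAI}, 2001.
\bibitem{nesterov} Y. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{sko} F. Sch\"afer, M. Katzfuss and H. Owhadi. Sparse Cholesky factorization by Kullback--Leibler minimization. \emph{SIAM J. Sci. Comput.}, 43:A2019--A2046, 2021.
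\bibitem{sso} F. Sch\"afer, T. J. Sullivan and H. Owhadi. Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. \emph{Multiscale Model. Simul.}, 19:688--730, 2021.
\bibitem{steinwart} I. Steinwart and C. Scovel. Fast rates for support vector machines using Gaussian kernels. \emph{Ann. Statist.}, 35:575--607, 2007.
\bibitem{tw} L. N. Trefethen and J. A. C. Weideman. The exponentially convergent trapezoidal rule. \emph{SIAM Rev.}, 56:385--458, 2014.
\end{thebibliography}

\end{document}
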